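\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\lac}{\ell^2_{\rm ac}(\N)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Wave operators for Hilbert--Schmidt perturbations]{Wave operators for Hilbert--Schmidt perturbations of the free Jacobi matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every Jacobi matrix that differs from the free one by a Hilbert--Schmidt operator, we prove existence and completeness of modified wave operators. The modifier is the Pr\"ufer phase evaluated on classical trajectories. This yields a necessary and sufficient condition for the existence of the ordinary wave operators, and a sufficient condition on the coefficients that is strictly weaker than the logarithmic condition of Denisov and Young. We also show that the Szeg\H{o} condition alone does not imply existence. Within the Szeg\H{o} class, a monotone bound $|\gamma_n|\le\Gamma_n$ on the Verblunsky coefficients guarantees existence if and only if $\Gamma_n=o((n\log n)^{-1/2})$.
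\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $J$ be the Jacobi matrix acting on $\ell^2(\N)$ by
\[
(Jf)_n=b_{n-1}f_{n-1}+v_nf_n+b_nf_{n+1},\qquad b_n>0,\quad v_n\in\R,
\]
where $f_0:=0$ and $b_0:=1/2$. The free matrix $J_0$ has $b_n=1/2$ and $v_n=0$. Throughout the paper, $J-J_0$ is Hilbert--Schmidt:
\begin{equation}\label{HS}
\{\epsilon_n\}\in\ell^2(\N),\qquad \epsilon_n:=|v_n|+|2b_{n-1}-1|.
\end{equation}
We are interested in the large-time behavior of $\Omega(T):=e^{-iTJ}e^{iTJ_0}$. Its strong limits $\Omega_\pm$ as $T\to\pm\infty$, if they exist, are the wave operators. They are called complete if their range is $\lac$, the absolutely continuous subspace of $J$.

Let $\rho$ be the canonical spectral measure of $J$ and let $p_n$ be its orthonormal polynomials, with $p_{-1}=0$. The measures that correspond to \eqref{HS} were described by Killip and Simon \cite{KS}. Among them is the Szeg\H{o} class, in which $\rho$ is supported on $[-1,1]$ and $\int_{-1}^1(1-x^2)^{-1/2}\log(d\rho/dx)\,dx>-\infty$. By Szeg\H{o}'s theorem and the Geronimus relations \cite[Sections 1.8, 1.9]{Simon}, this class consists of the matrices with
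\begin{equation}\label{ger}
\begin{split}
2b_{k+1}&=\bigl((1-\gamma_{2k-1})(1-\gamma_{2k}^2)(1+\gamma_{2k+1})\bigr)^{1/2},\\
2v_{k+1}&=\gamma_{2k}(1-\gamma_{2k-1})-\gamma_{2k-2}(1+\gamma_{2k-1}),
\end{split}
\end{equation}
where $\gamma_{-1}=-1$ and the Verblunsky coefficients $\{\gamma_n\}_{n\ge0}$ form an arbitrary square-summable sequence in $(-1,1)$. Denisov and Young \cite{DY} proved that $\Omega_\pm$ exist and are complete if $J$ is in the Szeg\H{o} class and
\begin{equation}\label{loga}
\lim_{n\to\infty}\log n\sum_{s=n}^{2n}|\gamma_s|^2=0 .
\end{equation}
Our first result describes the dynamics assuming neither the Szeg\H{o} condition nor \eqref{loga}.

To state it, let $\rho_0$ be the spectral measure of $J_0$, and for $\theta\in(0,\pi)$ put
\begin{gather*}
w(\theta):=\frac{d\rho_{\rm ac}}{d\rho_0}(\cos\theta),\qquad (U_0f)(\theta):=\sum_{n\ge1}f_n\sin n\theta,\\
(Uf)(\theta):=\sin\theta\sum_{n\ge1}f_np_{n-1}(\cos\theta).
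\end{gather*}
The map $U_0$ is unitary from $\ell^2(\N)$ onto $L^2(\frac2\pi d\theta)$. Since $\rho$ is discrete outside $[-1,1]$, the map $U$ is a partial isometry onto $L^2(\frac2\pi w\,d\theta)$ with initial space $\lac$. These maps turn $J_0$ and $J$, respectively, into multiplication by $\cos\theta$. For a bounded function $h$ we write $\M[h]:=U_0^{-1}hU_0$. The Jost polynomials (cf.\ \cite{GC,DS}) are
\begin{equation}\label{gn}
g_n(\theta):=z^n\bigl(2b_np_n(\cos\theta)-zp_{n-1}(\cos\theta)\bigr),\qquad z:=e^{i\theta}.
\end{equation}
They do not vanish on $(0,\pi)$, and $|g_n|$ and $\arg g_n$ are the usual Pr\"ufer variables, up to sign and the free rotation. At time $T>0$, a free wave of energy $\cos\theta$ is located near the site $n_T(\theta):=\lfloor T\sin\theta\rfloor$. We set
\[
G_T(\theta):=g_{n_T(\theta)}(\theta).
\]
The first-order approximation to $-\arg G_T$ is the phase of Dollard type \cite{Dollard}, $S_T(\theta):=W_{n_T(\theta)}(\theta)$, where
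\[
W_n(\theta):=\frac{X_n+Y_n\cos\theta}{\sin\theta},\qquad X_n:=\sum_{k=1}^nv_k,\qquad Y_n:=\sum_{k=1}^n(2b_{k-1}-1).
\]
The two phases give two modified wave operators, defined as the strong limits
\[
\Omega^P_+:=\lim_{T\to+\infty}\Omega(T)\,\M\bigl[|G_T|/G_T\bigr],\qquad
\Omega^D_+:=\lim_{T\to+\infty}\Omega(T)\,\M[e^{iS_T}].
\]
Complex conjugation transforms $\Omega(T)\M[h]$ into $\Omega(-T)\M[\bar h]$. Every statement below therefore has an equivalent for negative times, which we do not write out.

\begin{theorem}\label{thm:main}
Assume \eqref{HS}. Then $\Omega^P_+$ exists, ${\rm Ran}(\Omega^P_+)=\lac$, and $U\Omega^P_+f=w^{-1/2}U_0f$. Moreover, $\Omega_+$ exists if and only if $G_T$ converges in measure on $(0,\pi)$, and $\Omega^D_+$ exists if and only if $e^{iS_T}G_T$ does. Each of these two operators is complete whenever it exists.
\end{theorem}

The simpler phase $S_T$ is adequate at most times, and at all times under a mild additional assumption.

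\begin{theorem}\label{thm:dollard}
Assume \eqref{HS}.

{\rm(a)} There is a set $\mathcal B\subset[1,\infty)$ with $\int_{\mathcal B}dT/T<\infty$ such that, as $T\to\infty$ outside $\mathcal B$, the operators $\Omega(T)\M[e^{iS_T}]$ converge strongly to an isometry with range $\lac$.

{\rm(b)} The operator $\Omega^D_+$ exists and is complete if
\begin{equation}\label{pair}
\lim_{n\to\infty}\ \sum_{k=n}^{2n}\ \sum_{1\le d\le\sqrt k}\frac{\epsilon_k\epsilon_{k+d}}{d}=0 .
\end{equation}
\end{theorem}

We check in the Appendix that \eqref{pair} follows from
\begin{equation}\label{ent}
\lim_{n\to\infty}\sum_{k=n}^{2n}\epsilon_k^2\log(1/\epsilon_k)=0 .
\end{equation}
In turn, \eqref{ent} holds if $\log n\sum_{k=n}^{2n}\epsilon_k^2\to0$, and also if $\{\epsilon_n\}\in\ell^p(\N)$ for some $p<2$. For the ordinary wave operators we obtain the following.

\begin{corollary}\label{cor}
Assume \eqref{HS}. If $\Omega_+$ exists, then $(X_n,Y_n)$ has a finite limit along a set of integers of density one. Under \eqref{pair}, the converse is true as well. In particular, $\Omega_+$ exists and is complete if $J$ is in the Szeg\H{o} class and
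\begin{equation}\label{entg}
\lim_{n\to\infty}\sum_{s=n}^{2n}|\gamma_s|^2\log(1/|\gamma_s|)=0 .
\end{equation}
\end{corollary}

This contains the main theorem of \cite{DY} and its corollary. Condition \eqref{entg} is strictly weaker than \eqref{loga}, which can fail even for $\{\gamma_n\}\in\ell^1$. Our last result shows that such conditions cannot be dropped, so the nonlinear modifier in Theorem~\ref{thm:main} and the set $\mathcal B$ in Theorem~\ref{thm:dollard} are both needed.

\begin{theorem}\label{thm:sharp}
For a positive nonincreasing sequence $\{\Gamma_n\}$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\Gamma_n^2\,n\log n\to0$;
\item[(ii)] $\Omega_+$ exists for every $J$ in the Szeg\H{o} class with $|\gamma_n|\le\Gamma_n$ for all $n\ge0$;
\item[(iii)] $\Omega^D_+$ exists whenever $\{v_n\}\in\ell^2(\N)$, $b_n=1/2$ and $|v_n|\le\Gamma_n$ for all $n\ge1$.
\end{enumerate}
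\end{theorem}

Taking $\Gamma_n=c\,((n+2)\log(n+2))^{-1/2}$ with small $c$, we see that \eqref{loga} cannot be replaced by $\limsup_n\log n\sum_{s=n}^{2n}|\gamma_s|^2\le c'$ for any $c'>0$.

Apart from \cite{DY}, the closest earlier results concern the continuum. Christ and Kiselev \cite{CK} constructed modified wave operators for Schr\"odinger operators with potentials in $L^p$, $p<2$; see also \cite{DM}. Denisov \cite{D09} obtained convergence in the time average when $q(x)\log(2+x)\in L^2$, and asked whether $q\in L^2$ is enough. Theorem~\ref{thm:dollard}(a) answers the Jacobi counterpart of that question. We do not treat continuum operators here. For Dirac operators, whose free dynamics has no dispersion, Bessonov and Denisov \cite{BD23} showed that the Szeg\H{o} condition is the exact condition for scattering. Theorem~\ref{thm:sharp} shows that the dispersive case is different.

Several ideas in our proofs come from earlier work. The wave packets of width $\sqrt T$ are as in \cite{DY}. The evaluation of Jost functions on classical trajectories, combined with averaging in time, appears in \cite{D09}. Estimate \eqref{L2} below is a local version of the Deift--Killip bound \cite{DK}, and Lemma~\ref{lem:Pi} is close to the asymptotics of Damanik and Simon \cite{DS}. The use of a monotone quantity at an interior point to control oscillation on a nearby arc is modeled on the entropy estimates for polynomials on the circle in \cite{BD21,BN}. Finally, Muscalu, Tao and Thiele \cite{MTT} used a chirp to produce logarithmic growth in the quadratic term of the scattering expansion, and Denisov \cite{D26} used logarithmic growth of the phase to disprove pointwise asymptotics in the Szeg\H{o} class. Our counterexample rests on the same mechanism. The additional point is to place the resonance on the trajectory $n=T\sin\theta$, where Theorem~\ref{thm:main} detects it.

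Section~\ref{s2} studies the functions $G_T$. In Section~\ref{s3} we prove Theorems~\ref{thm:main} and~\ref{thm:dollard} and Corollary~\ref{cor}. Section~\ref{s4} contains the proof of Theorem~\ref{thm:sharp}. The Appendix compares the conditions on the coefficients.

\medskip
\noindent\textbf{Notation}
\begin{itemize}
\item Convergence in measure refers to Lebesgue measure, and $|E|$ is the Lebesgue measure of a set $E$.
\item In Sections~\ref{s2} and~\ref{s3}, $I$ is an arbitrary nondegenerate compact interval in $(0,\pi)\setminus\{\pi/2\}$, $\delta:={\rm dist}(I,\{0,\pi\})$, and
\[
R:=\{\xi+is:\ \delta/2\le\xi\le\pi-\delta/2,\ 0\le s\le1\}.
\]
\item $A\lesssim B$ means $A\le CB$, and $A\sim B$ means $A\lesssim B\lesssim A$. In Sections~\ref{s2} and~\ref{s3}, constants may depend on $I$ and $J$.
\item $T$ is a large time, $\eta:=T^{-1/2}$, and $\tau_{m,n}:=\sum_{m<k\le n}\epsilon_k^2$.
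\item $\|\cdot\|$ is the norm of $\ell^2(\N)$, and $0^2\log(1/0):=0$.
\end{itemize}

\section{Preliminary results on Jost polynomials}\label{s2}

Put $\tilde g_n(\theta):=z^{2n}g_n(-\theta)$, so that $\tilde g_n=z^{2n}\overline{g_n}$ for real $\theta$. From \eqref{gn},
\begin{equation}\label{pg}
2i\sin\theta\;p_{n-1}=z^{-n}(\tilde g_n-g_n),\qquad 4ib_n\sin\theta\;p_n=z^{-n}(z\tilde g_n-z^{-1}g_n).
\end{equation}
The three-term recurrence for $p_n$ therefore takes the form
\begin{equation}\label{rec}
\begin{pmatrix}g_k\\ \tilde g_k\end{pmatrix}
=\begin{pmatrix}1&0\\0&z^2\end{pmatrix}M_k\begin{pmatrix}g_{k-1}\\ \tilde g_{k-1}\end{pmatrix},\qquad
M_k(\theta)=\begin{pmatrix}\alpha_k(\theta)&\beta_k(\theta)\\ \beta_k(-\theta)&\alpha_k(-\theta)\end{pmatrix},
\end{equation}
where, with $\hat b:=2b_{k-1}$,
\[
\alpha_k=1+\frac{2v_k+(\hat b-1)(z^{-1}+\hat bz)}{2i\hat b\sin\theta},\qquad
\beta_k=\frac{(1-\hat b^2)z-2v_kz^2}{2i\hat b\sin\theta}.
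\]
We have $\det M_k=1$, because ${\rm diag}(z^{-1},z)M_k$ is similar to the usual transfer matrix taking $(2b_{k-1}p_{k-1},p_{k-2})$ to $(2b_kp_k,p_{k-1})$. For real $\theta$, it follows that $M_k$ preserves the form $Q(x,y):=|x|^2-|y|^2$, and so do
\[
N_k:=e^{i(W_k-W_{k-1})}M_k,\qquad L_k:={\rm diag}(1,z^2)N_k .
\]
Since $\alpha_k=1-i(W_k-W_{k-1})+O(\epsilon_k^2)$, we have
\begin{equation}\label{Nk}
N_k-{\rm Id}=\begin{pmatrix}O(\epsilon_k^2)&O(\epsilon_k)\\O(\epsilon_k)&O(\epsilon_k)\end{pmatrix}
\end{equation}
in a complex neighborhood of $R$. By Cauchy's estimate, the derivative $N_k'$ obeys the same entrywise bounds on $R$.

For $m\le n$, let $(A_{m,n},B_{m,n})$ be the first column of $L_n\cdots L_{m+1}$, equal to $(1,0)$ when $n=m$. Define
\[
Q_{m,n}:=|A_{m,n}|^2-|B_{m,n}|^2,\qquad t_{m,n}:=1/A_{m,n},\qquad r_{m,n}:=B_{m,n}/A_{m,n}.
\]
The last two are the renormalized transmission coefficient and the reflection coefficient of the block $(m,n]$. The basic fact is that $Q_{m,n}$ is almost increasing in $n$.

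\begin{lemma}\label{lem:mono}
There are $m_0$ and $C_0$ such that, for $m_0\le m\le n\le n'$ and at every point $\zeta=\xi+is\in R$,
\begin{equation}\label{mono}
0<Q_{m,n}\le e^{2C_0\tau_{n,n'}}Q_{m,n'},\qquad |r_{m,n}|<1,\qquad |t_{m,n}|\le e^{C_0\tau_{m,n}}\le2 .
\end{equation}
If $n>m$, then also
\begin{align}
|r_{m,n}|&\lesssim\sum_{m<l\le n}\epsilon_le^{-2s(n-l)},\label{r}\\
|t_{m,n}-t_{m,n-1}|&\lesssim\epsilon_n\min\Bigl(1,\sum_{m<l\le n}\epsilon_le^{-2s(n-l)}\Bigr).\label{dt}
\end{align}
\end{lemma}

\begin{proof}
Let $k$ be large, so that $\epsilon:=\epsilon_k$ is small. Denote by $(x_1,y_1)$ and $(x_0,y_0)$ the images of a vector $(x,y)$ under $N_k(\zeta)$ and $N_k(\xi)$. By \eqref{Nk} and the bound on $N_k'$,
\[
|x_1-x_0|\lesssim s(\epsilon^2|x|+\epsilon|y|),\qquad |y_1-y_0|\lesssim s\epsilon(|x|+|y|),
\]
while $|x_j|\lesssim|x|+\epsilon|y|$ and $|y_j|\lesssim\epsilon|x|+|y|$ for $j=0,1$. As $Q(x_0,y_0)=Q(x,y)$, we get
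\[
|Q(x_1,y_1)-Q(x,y)|\lesssim s\bigl(\epsilon^2|x|^2+\epsilon|x||y|+\epsilon|y|^2\bigr).
\]
Multiplication by ${\rm diag}(1,e^{2i\zeta})$ increases $Q(x_1,y_1)$ by
\[
(1-e^{-4s})|y_1|^2\ge\tfrac s4|y|^2-Cs\epsilon^2|x|^2 .
\]
We use $C\epsilon|x||y|\le|y|^2/16+4C^2\epsilon^2|x|^2$ and then $|x|^2=Q(x,y)+|y|^2$. For small $\epsilon$ this gives
\[
Q(L_k(\zeta)(x,y))\ge Q(x,y)+\tfrac s8|y|^2-C's\epsilon^2|x|^2\ge(1-C's\epsilon^2)\,Q(x,y).
\]
Iteration, starting from $Q_{m,m}=1$, proves \eqref{mono} when $m_0$ is large. Next, writing $N_{ij}$ for the entries of $N_n(\zeta)$,
\[
r_{m,n}=e^{2i\zeta}\,\frac{N_{21}+N_{22}r_{m,n-1}}{N_{11}+N_{12}r_{m,n-1}},\qquad
t_{m,n}=\frac{t_{m,n-1}}{N_{11}+N_{12}r_{m,n-1}}.
\]
Since $|r_{m,n-1}|<1$, the first identity gives $|r_{m,n}|\le e^{-2s}|r_{m,n-1}|+C\epsilon_n$, and \eqref{r} follows. The second gives $|t_{m,n}-t_{m,n-1}|\lesssim\epsilon_n^2+\epsilon_n|r_{m,n-1}|$, and \eqref{dt} follows.
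\end{proof}

The next lemma will be applied at two scales, $\ell\sim1$ and $\ell=\eta$.

\begin{lemma}\label{lem:harm}
Let $t$ be analytic on the closed half-disk $\{|\zeta-\zeta_0|\le2\ell,\ \Im(\zeta-\zeta_0)\ge0\}$, and let $|t|\le1+\mu$ there, with $0\le\mu\le1$. If $|c|=1$, then
\[
\ell^{-1}\int_{-\ell}^{\ell}|t(\zeta_0+x)-c|^2dx\le C\bigl(\mu+|t(\zeta_0+i\ell)-c|\bigr)
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
The harmonic function $(1+\mu)^2+1-2\Re(\bar ct)$ lies between $|t-c|^2$ and $3\mu+2|t-c|$. Write its value at $\zeta_0+i\ell$ as an integral against harmonic measure. By scaling, the density of that measure on the middle half of the diameter is at least a constant times $\ell^{-1}$.
\end{proof}

Summing \eqref{dt} and using Young's inequality, we find $|t_{m,n}-1|\lesssim\tau_{m,n}$ at the points of $R$ with imaginary part at least $\delta/4$. Finitely many applications of Lemma~\ref{lem:harm} with $\ell=\delta/4$ and $c=1$ now give
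\begin{equation}\label{L2}
\int_I|t_{m,n}(\xi+is)-1|^2d\xi\lesssim\tau_{m,n},\qquad 0\le s\le1/5,\quad m_0\le m\le n .
\end{equation}

\begin{lemma}\label{lem:Pi}
The functions $\Pi_n:=e^{iW_n}g_n$ converge in measure on $(0,\pi)$ to a function $\Pi$. Almost everywhere, $0<|\Pi|<\infty$ and $w\ge|\Pi|^{-2}$.
\end{lemma}

\begin{proof}
For $\theta\in I$, the matrix $L_n\cdots L_{m+1}$ preserves $Q$, so its first row $(A_{m,n},B')$ satisfies $|B'|^2=|A_{m,n}|^2-1$. Since $|\tilde g_m|=|g_m|$, \eqref{rec} gives
\begin{equation}\label{ratio}
|t_{m,n}|\le1,\qquad \bigl|t_{m,n}\Pi_n/\Pi_m-1\bigr|^2=1-|t_{m,n}|^2 .
\end{equation}
By \eqref{L2}, $\Pi_n/\Pi_m\to1$ in measure on $I$ as $n\ge m\to\infty$. Hence $\log|\Pi_n|$ and $\Pi_n/|\Pi_n|$ are Cauchy in measure on $I$. As $I$ is arbitrary, only the bound on $w$ remains to be proved.

Let $J^{(n)}$ have the coefficients $v_1,\dots,v_n,b_1,\dots,b_{n-1}$ of $J$ and be free otherwise, and let $\rho^{(n)}$ be its spectral measure. Let $\{y_k\}_{k\ge0}$ be the solution of its difference equation at energy $\cos\theta$ with $y_k=z^k$ for $k\ge n$. Constancy of Wronskians gives $y_0=g_n$ and, for real $\theta$, $\Im(y_1\bar y_0)=\sin\theta$. The Borel transform of $\rho^{(n)}$ is $-2y_1/y_0$, and we arrive at the classical formula $d\rho^{(n)}=|g_n|^{-2}d\rho_0$ on $(-1,1)$. Since $\rho^{(n)}\to\rho$ weakly and $|g_n|\to|\Pi|$ in measure, Fatou's lemma yields $d\rho\ge|\Pi|^{-2}d\rho_0$.
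\end{proof}

We turn to the trajectory $n=n_T(\theta)$. For $2^j\le T<2^{j+1}$, put
\[
m:=\lfloor2^{j-1}\sin\delta\rfloor,\qquad m':=2^{j+2},\qquad \tau:=\tau_{m,m'} .
\]
Then $m\sim m'\sim T$, and $\tau\to0$ as $T\to\infty$. Because $\pi/2\notin I$,
\begin{equation}\label{count}
|\{\xi\in I:n_T(\xi)=n\}|\lesssim T^{-1}\qquad\text{for every }n.
\end{equation}
For fixed $K\ge1$ and large $T$, this bound and Young's inequality give
\begin{equation}\label{Lam}
\int_I\Lambda_K^2\,d\xi\lesssim K^2\tau,\qquad \Lambda_K(\xi):=\sum_{|k-n_T(\xi)|\le K\sqrt T}\epsilon_k .
\end{equation}
In particular, $\Lambda_K\to0$ in measure on $(0,\pi)$. Define
\[
t_T(\theta):=t_{m,n_T(\theta)}(\theta),\qquad t_T^*(\xi):=t_{m,n_T(\xi)}(\xi+i\eta),\qquad \sigma_T:=t^*_T/|t^*_T| .
\]

\begin{definition}
A family of measurable functions $h_T$, defined and bounded by $1$ on the real $\eta$-neighborhood of $I$, is slowly varying if there are measurable functions $c_T$ on $I$ with $|c_T|\le1$ such that
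\begin{equation}\label{slow}
\lim_{T\to\infty}\int_I\eta^{-1}\int_{\xi-\eta}^{\xi+\eta}|h_T(\theta)-c_T(\xi)|^2\,d\theta\,d\xi=0 .
\end{equation}
\end{definition}

A product of two slowly varying families is slowly varying. The following theorem is the main input for Theorem~\ref{thm:main}. It makes no claim that the argument of $t_T$ is small.

\begin{theorem}\label{thm:slow}
Assume \eqref{HS}. The families $e^{iS_T}$ and $t_T$ are slowly varying, the latter with $c_T=\sigma_T$. Moreover,
\begin{equation}\label{GT}
|t_T^*|\to1,\qquad |t_T|\to1,\qquad t_Te^{iS_T}G_T\to\Pi
\end{equation}
in measure on $I$. Consequently, $|G_T|\to|\Pi|$ in measure on $(0,\pi)$.
\end{theorem}

\begin{proof}
Let $\xi\in I$ and $|\theta-\xi|\le\eta$. Then $|n_T(\theta)-n_T(\xi)|\le2\sqrt T$, so
\[
|S_T(\theta)-S_T(\xi)|\lesssim\Lambda_2(\xi)+\eta\sum_{k\le T}\epsilon_k .
\]
The last term tends to zero by \eqref{HS}. In view of \eqref{Lam}, $e^{iS_T}$ is slowly varying.

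At the point $\xi+i\eta$, with $n=n_T(\xi)$, the monotonicity \eqref{mono} gives
\[
e^{2C_0\tau}\ge|t_T^*(\xi)|^2=\frac{1-|r_{m,n}|^2}{Q_{m,n}}\ge e^{-2C_0\tau}\,(1-|r_{m,n}|^2)\,|t_{m,m'}|^2 .
\]
The indices of $t_{m,m'}$ do not depend on $\xi$, so $t_{m,m'}(\xi+i\eta)\to1$ in $L^2(I)$ by \eqref{L2}. By \eqref{r}, \eqref{count} and Young's inequality,
\[
\int_I|r_{m,n_T(\xi)}(\xi+i\eta)|^2d\xi\lesssim\frac1T\sum_{m<n\le m'}\Bigl(\sum_{m<l\le n}\epsilon_le^{-2\eta(n-l)}\Bigr)^2\lesssim\frac{\tau}{T\eta^2}=\tau .
\]
Thus $|t_T^*|\to1$ in measure, and in $L^1(I)$ by boundedness.

Apply Lemma~\ref{lem:harm} to $t_{m,n_T(\xi)}$ with $\zeta_0=\xi$, $\ell=\eta$ and $c=\sigma_T(\xi)$. By \eqref{dt}, replacing the index $n_T(\xi)$ with $n_T(\theta)$ causes an error $O(\Lambda_2(\xi))$. Therefore
\[
\eta^{-1}\int_{\xi-\eta}^{\xi+\eta}|t_T(\theta)-\sigma_T(\xi)|^2d\theta\lesssim\tau+\bigl||t_T^*(\xi)|-1\bigr|+\Lambda_2(\xi)^2 ,
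\]
and integration over $I$ proves \eqref{slow} for $t_T$. For each $\theta\in I$, the points $\xi\in I$ within distance $\eta$ of $\theta$ form a set of measure at least $\eta$. Since $|\sigma_T|=1$, it follows that $|t_T|\to1$ in $L^2(I)$. The last limit in \eqref{GT} now follows from \eqref{ratio} with $n=n_T(\theta)$, because $\Pi_m\to\Pi$ in measure.
\end{proof}

The argument of $t_T$ is the subject of the next theorem.

\begin{theorem}\label{thm:phase}
Assume \eqref{HS}. Then $\int_{T_0}^\infty\|t_T-1\|^2_{L^2(I)}\,dT/T<\infty$ for large $T_0$. If \eqref{pair} holds, then $\|t_T-1\|_{L^2(I)}\to0$.
\end{theorem}

\begin{proof}
The indices $m,m'$ are constant for $T\in[2^j,2^{j+1})$. For fixed $\xi\in I$, the set $\{T:n_T(\xi)=n\}$ has length $1/\sin\xi\lesssim1$. By Fubini's theorem and \eqref{L2},
\[
\int_{2^j}^{2^{j+1}}\|t_T-1\|_{L^2(I)}^2\frac{dT}T\lesssim2^{-j}\sum_{m<n\le m'}\|t_{m,n}-1\|^2_{L^2(I)}\lesssim\tau_{m,m'} .
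\]
The intervals $(m,m']$ have bounded overlap as $j$ varies, and the first claim follows.

For the second claim, let $I_k:=\{\xi\in I:T\sin\xi\ge k\}$. This set is an interval, possibly empty, and
\[
\int_I(t_T^*-1)\,d\xi=\sum_{m<k\le m'}\int_{I_k}(t_{m,k}-t_{m,k-1})(\xi+i\eta)\,d\xi .
\]
In the $k$-th term, use Cauchy's theorem to replace the bottom side of the rectangle $I_k\times[\eta,1]$ with the other three sides. The bound \eqref{dt} is nonincreasing in $s$, so the estimate for the top side is absorbed by that for the vertical sides. We obtain
\begin{align*}
\Bigl|\int_I(t^*_T-1)\,d\xi\Bigr|&\lesssim\sum_{m<l\le k\le m'}\epsilon_k\epsilon_l\int_\eta^1e^{-2s(k-l)}ds\\
&\le\tau+\sum_{m<l\le m'}\ \sum_{1\le d\le\sqrt m}\frac{\epsilon_l\epsilon_{l+d}}d+\tau\sum_{d>\sqrt m}\frac{e^{-2\eta d}}d .
\end{align*}
The last sum is at most $(\eta\sqrt m)^{-1}\lesssim1$. The middle term tends to zero by \eqref{pair}, since $m'\sim m$. As $|t_T^*|\to1$ in $L^1(I)$, we conclude that $\int_I\sigma_T\,d\xi\to|I|$. For unimodular functions this means $\sigma_T\to1$ in $L^2(I)$. Now \eqref{slow} with $h_T=t_T$ and $c_T=\sigma_T$ shows that $t_T\to1$ in $L^2(I)$.
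\end{proof}

\section{Existence and completeness of wave operators}\label{s3}

Fix a nonnegative $\omega\in C_c^\infty(-1,1)$ with integral one. For $\xi\in I$ and large $T$, let
\[
\omega_\xi(\theta):=\eta^{-1}\omega\bigl((\theta-\xi)/\eta\bigr),\qquad \psi_\xi:=e^{iTJ_0}U_0^{-1}\omega_\xi .
\]
We first record that these free wave packets are localized in space and, on average over $\xi$, in the energy of $J$.

\begin{lemma}\label{lem:packet}
For $\xi\in I$, $n\in\N$ and $\theta\in(0,\pi)$,
\begin{gather}
|\psi_\xi(n)|\lesssim(1+\eta|n-T\sin\xi|)^{-3},\qquad \Bigl|\sum_{n\ge1}\psi_\xi(n)e^{in\theta}\Bigr|\lesssim1,\label{space}\\
\int_I\|(J-\cos\xi)\psi_\xi\|^2d\xi\lesssim\eta .\label{energy}
\end{gather}
\end{lemma}

\begin{proof}
We have $\pi i\,\psi_\xi(n)=E(n)-E(-n)$, where
\[
E(n):=\int e^{i(T\cos x+nx)}\omega_\xi(x)\,dx,\qquad n\in\Z.
\]
Substitute $x=\xi+\eta y$. The phase becomes the sum of a constant, the linear term $\eta(n-T\sin\xi)y$, and a function of $y$ whose derivatives are bounded on $[-1,1]$ uniformly in $T,\xi,n$. Three integrations by parts give $|E(n)|\lesssim(1+\eta|n-T\sin\xi|)^{-3}$. This proves the first bound in \eqref{space}, and it shows that $\sum_{n\le0}|E(n)|\lesssim\eta^{-3}T^{-2}\le1$. By Fourier inversion, $\sum_{n\in\Z}E(n)e^{in\theta}=0$ for $\theta\in(0,\pi)$, since $\omega_\xi$ vanishes on $(-\pi,0)$. The second bound follows.

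For \eqref{energy}, the unitarity of $U_0$ gives $\|(J_0-\cos\xi)\psi_\xi\|^2\lesssim\eta^2\|\omega_\xi\|_{L^2}^2\lesssim\eta$. Also,
\[
\int_I\|(J-J_0)\psi_\xi\|^2d\xi\lesssim\sum_{n\ge1}(\epsilon_n^2+\epsilon_{n+1}^2)\int_I|\psi_\xi(n)|^2d\xi\lesssim(T\eta)^{-1}=\eta .\qedhere
\]
\end{proof}

On slowly varying data, $\Omega(T)$ acts asymptotically as multiplication by $G_T$.

\begin{lemma}\label{lem:frozen}
Let $h_T$ be slowly varying, and let $F$ be continuous with compact support in the interior of $I$. Then
\[
U\Omega(T)U_0^{-1}(h_TF)-G_Th_TF\to0\quad\text{in measure on }(0,\pi).
\]
\end{lemma}

\begin{proof}
Take $c_T$ from \eqref{slow} and put $F_T:=\int_Ic_T(\xi)F(\xi)\omega_\xi\,d\xi$. For large $T$, the integral $\int_I\omega_\xi(\theta)d\xi$ equals $1$ on the support of $F$ and is at most $1$ elsewhere. The Cauchy--Schwarz inequality, \eqref{slow} and the uniform continuity of $F$ give $\|h_TF-F_T\|_{L^2}\to0$. Since $w>0$ a.e.\ and $|G_T|$ converges in measure to a finite function, it suffices to prove the lemma with $F_T$ in place of $h_TF$. It also suffices to prove convergence on each set $Z=\{w\ge c\}$, $c>0$. We let constants depend on $c$ and $F$, so that $\|Uf\|_{L^2(Z)}\lesssim\|f\|$. We have
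\begin{equation}\label{sup}
U\Omega(T)U_0^{-1}F_T=e^{-iT\cos\theta}\int_Ic_T(\xi)F(\xi)\,U\psi_\xi\,d\xi .
\end{equation}

Fix $K\ge1$. Let $\psi'_\xi$ be the restriction of $\psi_\xi$ to $\{n:|n-T\sin\xi|\le K\sqrt T\}$, and let $\psi''_\xi:=\psi_\xi-\psi'_\xi$. By \eqref{space},
\begin{equation}\label{tails}
\|\psi_\xi\|_{\ell^1}\lesssim\eta^{-1},\qquad \|\psi_\xi''\|_{\ell^1}\lesssim\eta^{-1}K^{-2},\qquad \|\psi_\xi''\|^2\lesssim\eta^{-1}K^{-5}.
\end{equation}
Let $\mathbf 1_\xi$ be the indicator of $\{\theta:|\theta-\xi|\le K\eta\}$, and decompose
\[
U\psi_\xi=(1-\mathbf 1_\xi)U\psi_\xi+\mathbf 1_\xi U\psi_\xi''+\mathbf 1_\xi U\psi'_\xi .
\]
For $\xi\in I$ and $\theta\in(0,\pi)$ we have $|\cos\theta-\cos\xi|\gtrsim|\theta-\xi|$. Thus the Cauchy--Schwarz inequality gives
\begin{align*}
\|(1-\mathbf 1_\xi)U\psi_\xi\|_{L^1(Z)}&\lesssim(K\eta)^{-1/2}\|(J-\cos\xi)\psi_\xi\|,\\
\|\mathbf 1_\xi U\psi_\xi''\|_{L^1(Z)}&\lesssim(K\eta)^{1/2}\|\psi_\xi''\|\lesssim K^{-2}.
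\end{align*}
By \eqref{energy}, these two terms contribute $O(K^{-1/2})$ in $L^1(Z)$ to \eqref{sup}.

For the third term, let $|\theta-\xi|\le K\eta$ and write $G:=G_T(\theta)$. By \eqref{pg},
\[
U\psi'_\xi(\theta)=\frac1{2i}\sum_n\psi'_\xi(n)\bigl(z^n\overline{g_n(\theta)}-z^{-n}g_n(\theta)\bigr).
\]
The indices in this sum satisfy $|n-n_T(\theta)|\le3K\sqrt T$. Since $g_k/g_{k-1}=1+O(\epsilon_k)$ by \eqref{rec}, we have $|g_n(\theta)-G|\le|G|\,D(\theta)$, where $D:=e^{C\Lambda_{3K}}-1$. We replace $g_n(\theta)$ with $G$, and then $\psi'_\xi$ with $\psi_\xi$. By \eqref{tails}, the error is $O(|G|\eta^{-1}(D+K^{-2}))$. By \eqref{space}, the resulting sum is
\[
G\sum_{n\ge1}\psi_\xi(n)\sin n\theta+\frac{\overline G-G}{2i}\sum_{n\ge1}\psi_\xi(n)z^n=Ge^{iT\cos\theta}\omega_\xi(\theta)+O(|G|).
\]
Now integrate over those $\xi\in I$ for which $|\theta-\xi|\le K\eta$. The contribution of the third term to \eqref{sup} equals
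\[
G_TF_T+O\bigl(|G_T|\,(KD+K^{-1}+K\eta)\bigr).
\]
The implied constants do not depend on $K$. For fixed $K$, we have $D\to0$ and $|G_T|\to|\Pi|$ in measure. It remains to let $T\to\infty$ and then $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $F$ as in Lemma~\ref{lem:frozen}, and put
\[
f:=U_0^{-1}F,\qquad \Psi_T:=\Omega(T)U_0^{-1}(t_Te^{iS_T}F).
\]
Then $\|\Psi_T\|\le\|f\|$ by \eqref{ratio}. By Theorem~\ref{thm:slow} and Lemma~\ref{lem:frozen}, $U\Psi_T\to\Pi F$ in measure. Fatou's lemma gives $\int|\Pi F|^2w\,d\theta\le\int|F|^2d\theta$. Since $I$ and $F$ are arbitrary, Lemma~\ref{lem:Pi} now shows that $w=|\Pi|^{-2}$ a.e. Hence there is a unitary operator $V:\ell^2(\N)\to\lac$ with $UV=|\Pi|U_0$.

Let $\tilde f:=\M[\Pi/|\Pi|]f$. A bounded family in $L^2(w\,d\theta)$ that converges in measure converges weakly to the same limit. Therefore $\langle\Psi_T,V\tilde f\rangle\to\|V\tilde f\|^2=\|f\|^2$. Together with $\|\Psi_T\|\le\|f\|$, this implies $\|\Psi_T-V\tilde f\|\to0$. By \eqref{GT},
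\[
t_Te^{iS_T}-\frac{|G_T|}{G_T}\cdot\frac{\Pi}{|\Pi|}\to0
\]
boundedly in measure on $I$, so $\Omega(T)\M[|G_T|/G_T]\tilde f\to V\tilde f$. As $I$ and $F$ vary, the vectors $\tilde f$ span a dense subspace of $\ell^2(\N)$. Thus $\Omega^P_+$ exists and equals $V$.

Now let $h_T$ be either $1$ or $e^{iS_T}$. Suppose that $h_TG_T\to H$ in measure as $T\to\infty$ along some unbounded set. Then $|H|=|\Pi|$, and along the same set
\begin{equation}\label{factor}
\Omega(T)\M[h_T]=\Omega(T)\M\Bigl[\frac{|G_T|}{G_T}\Bigr]\,\M\Bigl[\frac{h_TG_T}{|G_T|}\Bigr]\to V\M\Bigl[\frac H{|H|}\Bigr]
\end{equation}
strongly. The limit has range $\lac$. Conversely, if $\Omega(T)\M[h_T]$ converges strongly, then Lemma~\ref{lem:frozen} shows that $G_Th_TF$ converges in measure for all $I$ and $F$. Hence so does $h_TG_T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dollard}]
By \eqref{GT} and \eqref{factor}, it is enough to show that $t_T\to1$ in $L^2(I)$ along the set of times in question, for a sequence of intervals $I=I^{(j)}$ covering $(0,\pi)\setminus\{\pi/2\}$. Indeed, then $e^{iS_T}G_T\to\Pi$ in measure along that set. Part (b) is thus a consequence of Theorem~\ref{thm:phase}.

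For (a), the same theorem allows us to choose $T_{j,k}$, $j,k\in\N$, so large that
\[
\mathcal B_{j,k}:=\{T\ge T_{j,k}:\|t_T-1\|_{L^2(I^{(j)})}>1/k\}
\]
has measure at most $2^{-j-k}$ with respect to $dT/T$. Here $t_T$ is the family associated with $I^{(j)}$. We take $\mathcal B:=\bigcup_{j,k}\mathcal B_{j,k}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Suppose that $\Omega_+$ exists. Then $G_T$ converges in measure, and $e^{iS_T}G_T\to\Pi$ outside $\mathcal B$. Hence, outside $\mathcal B$, $e^{iS_T}$ converges in $L^1$ to a unimodular function $h$. The set $\mathcal B$ has density zero. Take $I=[\pi/6,\pi/3]$. For $\theta\in I$ and $n<N$, the set $\{T:n_T(\theta)=n\}$ is a subinterval of $[0,2N]$ of length at least one. Therefore
\[
\frac1N\sum_{n<N}\|e^{iW_n}-h\|_{L^1(I)}\le\frac1N\int_0^{2N}\|e^{iS_T}-h\|_{L^1(I)}\,dT\to0 .
\]
It follows that $e^{i(W_n-W_{n'})}\to1$ in $L^1(I)$ as $n,n'\to\infty$ in a suitable set of density one.

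To conclude that $(X_n,Y_n)$ is Cauchy along this set, put $\varphi:=(X+Y\cos\theta)/\sin\theta$. We claim that $e^{i\varphi}\to1$ in $L^1(I)$ forces $(X,Y)\to0$. From $\varphi'\sin^2\theta=-X\cos\theta-Y$ we get $|\varphi'|+|\varphi''|\sim|X|+|Y|$ on $I$. By van der Corput's lemma, $\int_Ie^{i\varphi}d\theta\to0$ as $|X|+|Y|\to\infty$, so $(X,Y)$ stays bounded. At any limit point, $e^{i\varphi}\equiv1$. Then $\varphi'\equiv0$ and $X=Y=0$, as claimed.

Conversely, let $(X_n,Y_n)$ converge along a set of density one. By \eqref{count}, $S_T$ converges in measure, so $\M[e^{-iS_T}]$ converges strongly. Under \eqref{pair}, Theorem~\ref{thm:dollard}(b) then shows that $\Omega_+$ exists.

Finally, let $J$ be in the Szeg\H{o} class. By \eqref{ger}, the sequences
\[
2v_{k+1}-(\gamma_{2k}-\gamma_{2k-2})\qquad\text{and}\qquad 2b_{k+1}-1-\tfrac12(\gamma_{2k+1}-\gamma_{2k-1})
\]
are summable, so $X_n$ and $Y_n$ converge. By Lemma~\ref{lem:app}, \eqref{entg} implies \eqref{pair}. Thus $\Omega_+$ exists, and it is complete by Theorem~\ref{thm:main}.
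\end{proof}

\section{Nonexistence of wave operators in the Szeg\H{o} class}\label{s4}

We construct a potential that oscillates with frequency $2\theta$ near the site $T\sin\theta$. At time $T$, all waves in a range of energies are then in resonance simultaneously.

Fix $\kappa>0$ and a nonzero $\chi\in C_c^\infty(1/2,2/3)$ with $0\le\chi\le1$. For large $T$ and $0\le k\le T$, let
\[
a:=\Bigl(\frac{\kappa}{T\log T}\Bigr)^{1/2},\qquad \theta_k:=\arcsin\frac kT,\qquad e_k:=\exp\Bigl(2iT\int_0^{k/T}\arcsin y\,dy\Bigr).
\]
Put $\mu^{(T)}_k:=a\chi(k/T)\Im e_k$ for $k\le T$, and $\mu_k^{(T)}:=0$ for $k>T$.

\begin{lemma}\label{lem:chirp}
Let $b_k=1/2$ for all $k$, and let $v_k=\frac12(\mu^{(T)}_k-\mu^{(T)}_{k-1})$ for $T/5\le k\le T$. Fix $\theta\in(0,\pi/2)$ with $1/2<\sin\theta<2/3$. Then, uniformly in the remaining values of $v_k$,
\[
\frac{G_T(\theta)}{G_{T/2}(\theta)}\to\exp\Bigl(\frac{i\kappa}{16}\,\chi^2(\sin\theta)\cos\theta\Bigr),\qquad T\to\infty .
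\]
\end{lemma}

\begin{proof}
In this proof, constants depend only on $\theta$, $\kappa$ and $\chi$. Note that $a^2T\to0$. Let $\nu_k:=v_k/\sin\theta$ and $u_k:=z^{2k}\overline{g_{k-1}}/g_{k-1}$, so that $|u_k|=1$. For $T/5\le k\le T$ we have $\nu_k=O(a)$, and \eqref{rec} gives
\begin{equation}\label{pruf}
\frac{g_k}{g_{k-1}}=1-i\nu_k(1-u_k),\qquad u_{k+1}=z^2\bigl(u_k-i\nu_k(1-u_k)^2\bigr)+O(a^2).
\end{equation}
All sums below run over $T/2<k\le T\sin\theta-\sqrt T$. The potential vanishes for $n_{T/2}(\theta)<k\le T/2$, and the last $\sqrt T$ factors $g_k/g_{k-1}$ up to $k=n_T(\theta)$ contribute $1+O(a\sqrt T)$. Also, $\sum\nu_k=O(a)$ by telescoping, and $\sum\nu_k^2=O(a^2T)$. Hence
\begin{equation}\label{exp}
G_T(\theta)/G_{T/2}(\theta)=\exp\Bigl(i\sum\nu_ku_k+o(1)\Bigr).
\end{equation}
In the range of summation, $e_{k\pm1}=e^{\pm2i\theta_k}e_k+O(1/T)$, so
\begin{equation}\label{nu}
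\nu_k=d_ke_k+\bar d_k\bar e_k+O(a/T),\qquad d_k:=\frac{a\chi(k/T)e^{-i\theta_k}\sin\theta_k}{2\sin\theta}.
\end{equation}
The detuning $\Delta_k:=\theta-\theta_k\sim(T\sin\theta-k)/T$ satisfies
\begin{equation}\label{Del}
\Delta_k\gtrsim T^{-1/2},\quad \sum\Delta_k^{-1}\lesssim T\log T,\quad\sum\Delta_k^{-2}\lesssim T^{3/2},\quad\sum\Delta_k^{-3}\lesssim T^2 .
\end{equation}

We will sum by parts twice. Let $(p,q)$ be either $(\pm1,1)$ or a nonzero pair with $p\in\{0,\pm2\}$ and $q\in\{0,1,2\}$. Put $P_k:=e_k^pu_k^q$ and $\lambda_k:=e^{2i(p\theta_k+q\theta)}$. Since $1/2<\theta_k<\theta<3/4$, we have $|1-\lambda_k|\sim\Delta_k$ when $p=-q$, and $|1-\lambda_k|\sim1$ in all other cases. By \eqref{pruf},
\begin{equation}\label{step}
P_{k+1}-\lambda_kP_k=-iq\lambda_k\nu_ke_k^pu_k^{q-1}(1-u_k)^2+O(1/T)=O(a).
\end{equation}
For any coefficients $c_k$, with $h_k:=c_k/(1-\lambda_k)$, summation by parts gives
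\begin{equation}\label{abel}
\sum c_kP_k=\sum h_k(P_{k+1}-\lambda_kP_k)+O\Bigl(\max|h_k|+\sum|h_{k+1}-h_k|\Bigr).
\end{equation}

First apply \eqref{abel} with $(p,q)=(1,1)$, $c_k=d_k$, and with $(p,q)=(-1,1)$, $c_k=\bar d_k$. Denote the corresponding quantities by $\lambda_k^\pm$ and $h_k^\pm$. We have
\[
|h_k^\pm|\lesssim a\Delta_k^{-1},\qquad |h^\pm_{k+1}-h^\pm_k|\lesssim aT^{-1}\Delta_k^{-2}.
\]
By \eqref{nu}--\eqref{step}, all the error terms are $O(a\sqrt T)$, and
\[
\sum\nu_ku_k=-i\sum\bigl(\lambda_k^+h_k^+e_k+\lambda_k^-h_k^-\bar e_k\bigr)\bigl(d_ke_k+\bar d_k\bar e_k\bigr)(1-u_k)^2+o(1).
\]
Expanding the product yields sums $\sum c_ke_k^pu_k^q$ with $p\in\{0,\pm2\}$, $q\in\{0,1,2\}$, and
\[
|c_k|\lesssim a^2\Delta_k^{-1},\qquad |c_{k+1}-c_k|\lesssim a^2T^{-1}\Delta_k^{-2}.
\]
When $(p,q)\ne(0,0)$, apply \eqref{abel} again. Now $|h_k|\lesssim a^2\Delta_k^{-2}$ and $|h_{k+1}-h_k|\lesssim a^2T^{-1}\Delta_k^{-3}$. By \eqref{Del} and \eqref{step}, each such sum is $O(a^3T^{3/2}+a^2T)=o(1)$. Only the terms with $p=q=0$ remain. Since $\lambda_k^-=e^{2i\Delta_k}$,
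\[
\sum\nu_ku_k=-i\sum|d_k|^2\Bigl(\frac{\lambda_k^+}{1-\lambda_k^+}+\frac{\lambda_k^-}{1-\lambda_k^-}\Bigr)+o(1)=\sum\frac{|d_k|^2}{2\Delta_k}+o(1).
\]
Finally,
\[
|d_k|^2=\frac{a^2}4\bigl(\chi^2(\sin\theta)+O(\Delta_k)\bigr),\qquad \frac1{\Delta_k}=\frac{T\cos\theta}{T\sin\theta-k}+O(1),
\]
and $\sum(T\sin\theta-k)^{-1}=\frac12\log T+O(1)$. Hence
\[
\sum\nu_ku_k=\frac{a^2T\log T}{16}\,\chi^2(\sin\theta)\cos\theta+o(1).
\]
Since $a^2T\log T=\kappa$, the lemma follows from \eqref{exp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
If (i) holds, then $\log n\sum_{s=n}^{2n}\Gamma_s^2\to0$. Statements (ii) and (iii) then follow from Lemma~\ref{lem:app}, Corollary~\ref{cor} and Theorem~\ref{thm:dollard}(b).

Suppose that (i) fails. By monotonicity, there are $\kappa>0$ and integers $T_j$, with $T_1$ as large as we wish, such that
\[
\Gamma_{2T_j}^2\ge\frac\kappa{T_j\log T_j},\qquad T_{j+1}\ge T_j^2 .
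\]
Let $\mu:=\sum_j\mu^{(T_j)}$. The summands have disjoint supports, $|\mu_k|<1$, and $\sum_k\mu_k^2\le\sum_j\kappa/\log T_j<\infty$. Let $J$ have the coefficients $b_k=1/2$ and $v_k=\frac12(\mu_k-\mu_{k-1})$. Then $\{v_k\}\in\ell^2(\N)$ and $|v_k|\le\Gamma_k$.

If $G_T$ converged in measure, its limit would have modulus $|\Pi|>0$, and $G_{T_j}/G_{T_j/2}$ would tend to $1$ in measure. By Lemma~\ref{lem:chirp}, this ratio tends to a limit different from $1$ at every point of a nonempty open set. So $G_T$ does not converge in measure. Neither does $e^{iS_T}G_T$, because $X_n=\mu_n/2\to0$ and $Y_n=0$. By Theorem~\ref{thm:main}, neither $\Omega_+$ nor $\Omega_+^D$ exists for $J$. Thus (iii) fails.

Now put $\gamma_{2k-2}:=\mu_k$ and $\gamma_{2k-1}:=0$ for $k\ge1$. Then $|\gamma_n|\le\Gamma_n$, and \eqref{ger} defines a matrix $\tilde J$ in the Szeg\H{o} class. For $k\ge2$, its coefficients are $\tilde v_k=v_k$ and $\tilde b_k=\frac12(1-\mu_k^2)^{1/2}$. Hence $J-\tilde J$ is trace class. By the Kato--Rosenblum theorem \cite[Theorem XI.8]{RS}, $e^{-iTJ}e^{iT\tilde J}$ converges strongly on the absolutely continuous subspace of $\tilde J$. If the wave operator of $\tilde J$ existed, its range would be that subspace, and
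\[
e^{-iTJ}e^{iTJ_0}=\bigl(e^{-iTJ}e^{iT\tilde J}\bigr)\bigl(e^{-iT\tilde J}e^{iTJ_0}\bigr)
\]
would converge strongly. We have just shown that it does not. Thus (ii) fails as well.
\end{proof}

\section{Appendix: comparison of the conditions}

\begin{lemma}\label{lem:app}
Let $\{\epsilon_k\}\in\ell^2(\N)$ be nonnegative.
\begin{enumerate}
\item[(a)] Condition \eqref{ent} implies \eqref{pair}.
\item[(b)] Condition \eqref{ent} holds if $\log n\sum_{k=n}^{2n}\epsilon_k^2\to0$, or if $\{\epsilon_k\}\in\ell^p(\N)$ for some $p<2$. It is preserved under finite sums and under domination of sequences.
\item[(c)] In the Szeg\H{o} class, \eqref{loga} implies \eqref{entg}, and \eqref{entg} implies \eqref{ent}.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $n$ be so large that $\epsilon_k\le1/2$ for $k\ge n$. All indices in \eqref{pair} lie in $[n,4n]$. We assign each pair to an index at which $\epsilon$ takes the larger of its two values. If $k\ge n$ and $\epsilon_k>0$, splitting at $|k-l|=\epsilon_k^{-2}$ and using the Cauchy--Schwarz inequality gives
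\[
\sum_{l\ne k,\ \epsilon_l\le\epsilon_k}\frac{\epsilon_k\epsilon_l}{|k-l|}
\lesssim\epsilon_k^2\sum_{d\le\epsilon_k^{-2}}\frac1d+\epsilon_k\|\epsilon\|\Bigl(\sum_{d>\epsilon_k^{-2}}\frac1{d^2}\Bigr)^{1/2}
\lesssim\epsilon_k^2\log(1/\epsilon_k).
\]
It remains to sum over $k\in[n,4n]$.

(b) The function $\Phi(x):=x^2\log(1/x)$ increases on $[0,1/2]$ and satisfies $\Phi(Cx)\le C^2\Phi(x)$ for $C\ge1$. This gives the last assertion. The first follows from $\Phi(x)\le(x^2+n^{-2})\log n$, valid for $n\ge2$, and from $\Phi(x)\le C_px^p$.

(c) The first implication is (b) applied to $\{|\gamma_s|\}$. The second follows from the above properties of $\Phi$, since \eqref{ger} gives $\epsilon_k\lesssim\max_{2k-5\le s\le2k-2}|\gamma_s|$ for $k\ge3$.
\end{proof}

\end{document}
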